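\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Gb}{\overline{G}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}

\begin{document}

\title[The conifold gap and direct integration]{The conifold gap and direct integration for $[\CC^3/G]$}
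\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G\subset \mathrm{SL}_3(\CC)$ be any finite subgroup containing the center. We prove the conifold gap conjecture for the orbifold $[\CC^3/G]$ in all genera. Each irreducible representation of $G$ contributes one polar term. We then show that the gap and the holomorphic anomaly equations determine every non-equivariant Gromov-Witten invariant of $[\CC^3/G]$ from genus 0 data. The group may be nonabelian, and no mirror curve is used. The proof requires a vanishing of Hodge integrals, derived in the Appendix from the Toda equation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Overview}
Let $\omega=e^{2\pi\sqrt{-1}/3}\cdot\mathrm{Id}$ generate the center $\ZZ_3$ of $\mathrm{SL}_3(\CC)$. Throughout the paper,
$$\ZZ_3\subset G\subset \mathrm{SL}_3(\CC)$$
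is the preimage of an arbitrary finite subgroup $\Gb\subset\mathrm{PGL}_3(\CC)$. The trivial subgroup gives the orbifold $[\CC^3/\ZZ_3]$ of \cite{ABK,LP}. The other cases include the imprimitive series and the Hessian, icosahedral, Klein, and Valentiner groups. When $G$ acts irreducibly, no nontrivial torus commuting with $G$ preserves the volume form, so the methods of toric Calabi-Yau geometry do not apply.

We prove two main results about the Gromov-Witten potentials of $[\CC^3/G]$ in genus $g\geq 2$:
\begin{enumerate}
\item[(i)] The conifold gap holds. The polar terms are
$$\frac{B_{2g}}{2g(2g-2)}\,a_\rho^{2-2g}\,,$$
with one vanishing period $a_\rho$ for each irreducible representation $\rho$ of $G$.
\item[(ii)] The gap fixes the holomorphic ambiguity in every genus. Direct integration therefore computes all invariants which are defined without equivariant parameters.
\end{enumerate}

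\subsection{Direct integration}
The holomorphic anomaly equations of \cite{BCOV} determine the genus $g$ potential of a Calabi-Yau 3-fold from lower genus, up to a holomorphic ambiguity. The gap \cite{GV,HK} is a conjectural boundary condition on the ambiguity. Haghighat, Klemm, and Rauch \cite{HKR} argued that it suffices in all genera for local geometries.

For $[\CC^3/\ZZ_3]$ and local $\PP^2$, the anomaly equations are due to Lho-Pandharipande \cite{LP} and Coates-Iritani \cite{CI}. Brini \cite{Br} proved the gap and so completed direct integration in that case. In the toric setting, topological recursion on the mirror curve yields the anomaly equations \cite{FLYZ} and gap theorems \cite{CCFZ1,CCFZ2}; see also \cite{XY}. Chang, Guo, You, and Zhang \cite{CGYZ} proved the gap for the quintic and other one-parameter models. For nonabelian quotients, see \cite{BG,BM}, which concern subgroups of $\mathrm{SO}(3)$ and $\mathrm{SU}(2)$. The crepant resolutions there have no compact divisors.

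Our proof starts from the Fano orbifold $[\PP^2/\Gb]$. In genus 0, the canonical bundle of a Fano manifold is governed by Dubrovin's second structure connection \cite{Du,IMM}. We apply the corresponding Laplace transform to the $\mathbf R$-matrix. As in \cite{CGYZ}, the pole is then traced to a theory of rank 1. Lemma \ref{vertex} is our counterpart of their cone-vertex gap theorem, with a different proof.

\subsection{Orbifold cohomology}
For $h\in G$, write the eigenvalues as $e^{2\pi\sqrt{-1}\alpha_n}$ with $0\leq\alpha_1\leq\alpha_2\leq\alpha_3<1$. The age of $h$ is $\sum\alpha_n$. A conjugacy class of age 1 is {\em compact} if $\alpha_1>0$ and {\em noncompact} otherwise. The class of $\omega$ is compact. The class sums $\phi_h$ form a basis of
$$H^*_{\mathrm{orb}}([\CC^3/G])=Z(\CC G)\,.$$
For $t=\sum_{\mathrm{age}(h)=1}t_h\phi_h$, the Gromov-Witten potential is
$$\mathcal F_g(t)=\sum_{n}\frac1{n!}\int_{\Mb_{g,n}(BG)}c_{3g-3+n}(-R\pi_*f^*\CC^3)\,\prod_{r=1}^n\mathrm{ev}_r^*(t)\,.$$
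If some insertion is compact, the moduli space of maps to $[\CC^3/G]$ is proper, and the integral is a non-equivariant invariant. The remaining integrals are equivariant invariants for the scaling action.

Let $S=[\PP^2/\Gb]$ and $H=H^*_{\mathrm{orb}}(S)$. Let $\eta$ be the pairing, $p$ the hyperplane class, and $\mu=\deg_\CC-1$ the grading operator. In Section \ref{basis}, we define a basis $\varphi_h$ of $H$ indexed by the conjugacy classes of $G$, with
$$\varphi_\omega=\one\,,\qquad \varphi_{\id}=p\,.$$
The eigenvalue of $\mu$ on $\varphi_h$ is $-3\alpha_1(h)$ if $h$ has age at most 1, and is positive if $h$ has age 2. Let $\star$ be the quantum product of $S$, with Novikov variable 1, at the point
$$\tau=\sum_{\mathrm{age}(h)\leq1}\tau_h\varphi_h\,.$$
Write $\theta=\tau_\omega$ and $q=e^{\tau_\id}$. The variables of the noncompact classes are the {\em masses}, denoted by $m$. When attached to $\tau$, $\varphi$, or to the tensors below, the indices $i,j,k$ run over the compact classes.

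Let $\ell$ be minimal such that all curves in $S$ have degree in $\frac1\ell\ZZ$. The ring
$$\cP=\CC[[m]][q^{1/\ell},\tau_i]$$
is graded by the weights
$$\mathrm{wt}(m)=0\,,\qquad \mathrm{wt}(q)=3\,,\qquad\mathrm{wt}(\tau_i)=3\alpha_1(i)>0\,.$$
The structure constants of $\star$ lie in $\cP$. Define
$$E=3p-\mu\tau\,,\qquad U=E\star\,,\qquad W_h=U^{-1}\varphi_h\star\,.$$
The discriminant $\det U$ is homogeneous and is monic in $\theta$.

\subsection{Holomorphic anomaly for $[\CC^3/G]$}
The propagators are free variables $\Delta^{ij}=\Delta^{ji}$ of weight $\mathrm{wt}(\tau_i)+\mathrm{wt}(\tau_j)$. Let
$$\mathcal A=\cP[(\det U)^{-1}][\Delta^{ij}]\,.$$
Split $\mu=\mu_++\mu_-$ into its positive and negative parts, and define endomorphisms of $H$ by
$$\Delta v=\sum_{i,j}\Delta^{ij}\,\eta(\varphi_j,v)\,\varphi_i\,,\qquad Y=\mu_++\Delta\,.$$
The adjoint $Y^*=\Delta-\mu_-$ takes values in the span of the $\varphi_i$. Extend $\partial_h=\partial/\partial\tau_h$ to a derivation $\sD_h$ of $\mathcal A$, and define $\Gamma^k_{hh'}\in\mathcal A$, by
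\begin{equation}\label{ric}
\sD_h\Delta=Y^*W_hY\,,\qquad \sum_k\Gamma^k_{hh'}\varphi_k=Y^*W_h\varphi_{h'}\,.
\end{equation}
We will see that $\partial_h\Delta=Y^*W_hY$ has a unique power series solution $\Delta^{\mathrm{orb}}(\tau)$ vanishing at $\tau=0$. The mirror map $t_h=\tau_h+O(\tau^2)$ is then given by the solutions of
\begin{equation}\label{mm}
\partial_h\partial_{h'}t+\sum_k\Gamma^k_{hh'}\big|_{\Delta=\Delta^{\mathrm{orb}}}\,\partial_kt=0\,.
\end{equation}

Given $\sF_g\in\mathcal A$ for $g\geq2$, we use the notation
$$\sF_{1,i}=\tfrac12\,\mathrm{tr}\big((Y-\tfrac16)W_i\big)\,,\qquad \sF_{g,i}=\sD_i\sF_g\quad (g\geq 2)\,,$$
$$\sF_{g,ij}=\sD_i\sF_{g,j}+\sum_k\Gamma_{ij}^k\sF_{g,k}\quad (g\geq 1)\,.$$

\begin{Thm}\label{hae}
There are elements $\sF_g\in\mathcal A$ of weight $0$, for $g\geq2$, which satisfy:
\begin{enumerate}
\item[(i)] $(\det U)^{2g-2}\,\sF_g\in\cP[\Delta^{ij}]$,
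\item[(ii)] $\mathcal F_g(t(\tau))=\sF_g\big|_{\Delta=\Delta^{\mathrm{orb}}}$,
\item[(iii)] the holomorphic anomaly equations
$$d_\Delta\sF_g=\frac12\sum_{i,j}\Big(\sF_{g-1,ij}+\sum_{g'=1}^{g-1}\sF_{g',i}\,\sF_{g-g',j}\Big)\,d\Delta^{ij}\,.$$
\end{enumerate}
\end{Thm}

The case $G=\ZZ_3$ is compared with \cite{LP} in Section \ref{calc}.

\subsection{The conifold gap}
Let $\cO$ be the ring of power series in all the $\tau_h$ other than $\theta$. The product $\star$ is semisimple, with idempotents indexed by the irreducible representations $\rho$ of $G$. Let $u_\rho\in\theta+\cO$ be the eigenvalues of $U$. Let
$$\sL_\rho(z)=\sum_{n\geq0}\sL_{n,\rho}\,z^n\in H^\vee\otimes\cO[[z]]$$
be the rows of the inverse $\mathbf R$-matrix of $S$ in the normalized idempotent basis. These are genus 0 data, see Section \ref{Rmat}. Define
\begin{equation}\label{van}
\Pi_\rho=\sum_{n\geq0}\frac{(-u_\rho)^n}{n!}\,\sL_{n,\rho}\,,\qquad
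a_\rho=\sum_{n\geq0}\frac{(-1)^n\,u_\rho^{n+1}}{(n+1)!}\,\sL_{n,\rho}(\one)\,.
\end{equation}
The covector $\Pi_\rho$ is the vanishing cycle of the second structure connection along $u_\rho=0$, and $a_\rho$ is the vanishing period.

For each cube root of unity $\nu$, let
$$\cO_\nu=\cO[[\theta+3\nu]]\,,\qquad I_\nu=\{\rho\ |\ \rho(\omega)=\nu^{-1}\}\,.$$
The divisor $u_\rho=0$ passes through the closed point of $\cO_\nu$ exactly when $\rho\in I_\nu$. A {\em conifold frame} at $\nu$ is a choice of values $\Delta^{ij}\in\cO_\nu$ for which
$$\Pi_\rho Y=0\quad\text{for all }\rho\in I_\nu\,.$$
In other words, the polarization $\mathrm{Im}\,Y$ is annihilated by the vanishing cycles. Conifold frames exist by Lemma \ref{frames}. We do not require them to be flat.

\begin{Thm}\label{gap}
For every $g\geq2$ and every conifold frame at $\nu$,
$$\sF_g-\frac{B_{2g}}{2g(2g-2)}\sum_{\rho\in I_\nu}a_\rho^{2-2g}\ \in\ \cO_\nu\,.$$
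\end{Thm}

\begin{Thm}\label{det}
Let $\sF'_g\in\mathcal A$, for $g\geq2$, be elements of weight $0$ which satisfy the holomorphic anomaly equations and the gap condition of Theorem \ref{gap}. Then
$$\sF'_g-\sF_g\in\CC[[m]]\,.$$
In particular, the two conditions determine all Gromov-Witten invariants of $[\CC^3/G]$ of genus $g\geq 2$ with at least one compact insertion.
\end{Thm}

The results have two limitations. The hypothesis $\omega\in G$ provides the variable $\theta$, on which the method depends, and we prove nothing about groups which do not contain $\omega$. Also, Theorem \ref{det} does not determine the purely equivariant invariants.

\section{Genus 0 theory for $[\PP^2/\Gb]$}

\subsection{Basis}\label{basis}
The eigenvalues of $h\in G$ can be written uniquely as $e^{2\pi\sqrt{-1}b_n}$ with
$$b_1\leq b_2\leq b_3\leq b_1+1\,,\qquad b_1+b_2+b_3=1\,.$$
In ages 0, 1, and 2, the vector $b(h)$ is
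$$(0,0,1)\,,\qquad(\alpha_1,\alpha_2,\alpha_3)\,,\qquad(\alpha_3-1,\alpha_1,\alpha_2)$$
respectively. By uniqueness,
\begin{equation}\label{rot}
b(\omega^{-1}h)=\big(b_2-\tfrac13,\ b_3-\tfrac13,\ b_1+\tfrac23\big)\,.
\end{equation}

Let $V_h\subset\CC^3$ be the eigenspace for $e^{2\pi\sqrt{-1}b_1}$, and let $c(h)<\dim V_h$ be the number of $n$ with $b_n=b_1+1$. Define
$$\beta_h=p^{c(h)}\in H^*(\PP(V_h))\subset H^*\big((\PP^2)^{\bar h}\big)\,.$$
By \eqref{rot}, the three lifts $h$ of $\bar h\in\Gb$ give a basis of the cohomology of the fixed locus. The component $\PP(V_h)$ has age $1-3b_1-c(h)$, so
$$\mu\,\beta_h=-3b_1(h)\,\beta_h\,.$$
Taking invariants in $h\mapsto\beta_h$ yields an isomorphism
$$\varphi:Z(\CC G)\to H\,.$$
Set $\varphi_h=\varphi(\phi_h)$. We also note, from \eqref{rot},
\begin{equation}\label{sum0}
b_1(h)+b_1(\omega h)+b_1(\omega^2h)=0\,.
\end{equation}

\subsection{Calculation of the quantum product}
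Let $[x]$ denote the coefficient of the identity in $x\in\CC G$. Examples of the following ring were studied in physics in \cite{Za}.

\begin{Lemma}\label{QH}
At $\tau=0$, we have
$$\varphi(x)\star\varphi(y)=\varphi(\omega^{-1}xy)\,,\qquad \eta(\varphi(x),\varphi(y))=\frac{3}{|G|}\,[xy]\,.$$
\end{Lemma}

\begin{proof}
We will show, for all large $n$,
\begin{equation}\label{fixed}
\eta\big(\varphi(x_1)\star\varphi(x_2)\star\varphi(x_3),\,p^{\star n}\big)=\frac3{|G|}\,[\omega^{-n-1}x_1x_2x_3]\,.
\end{equation}
For $x_3=\omega$, the right side is a nondegenerate form of period 3 in $n$. Hence $p^{\star3}=\one$, and \eqref{fixed} then holds for $n=0$, which is the Lemma.

The left side of \eqref{fixed} is the virtual count of maps whose domain stabilizes to a fixed general $(n+3)$-pointed line. After composing with $S\to B\Gb$, it becomes $1/|\Gb|$ times a sum over triples in $\Gb$ with product 1. Each triple defines a flat $\PP^2$-bundle over an orbifold line $\mathcal C$ and contributes a count of stable sections. Let $h_1h_2h_3=\omega^k$. We must prove that the count with insertions
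$$\beta_{h_1},\ \beta_{h_2},\ \beta_{h_3},\ p,\ldots,p\,,$$
summed over all degrees, is 1 if $k\equiv n+1$ mod 3 and is 0 otherwise.

Take the flat orbifold bundle of rank 3 with monodromies $h_1,h_2,h_3$, and $\omega^{-k}$ at an auxiliary point. Tensor with an orbifold line bundle of ages $-b_1(h_r)$ and $k/3$ mod $\ZZ$. The result descends to a bundle $\mathcal V$ on $\mathcal C$ whose projectivization is our $\PP^2$-bundle. The invariant part of the fiber at the $r^{th}$ marking is $V_{h_r}$. The choices of line bundle correspond to the possible degrees of sections, by requiring $\cO_{\PP(\mathcal V)}(-1)$ to have degree 0 on the section. We have
$$\deg\mathcal V\in k-3\sum_r b_1(h_r)+3\ZZ\,,\qquad \chi(\mathcal V)\in k+\sum_r c(h_r)+3\ZZ\,,$$
and each value occurs once. The virtual dimension is $\chi(\mathcal V)-1$, while the insertions have codimension $n+\sum c(h_r)$. So no degree contributes unless $k\equiv n+1$, and then exactly one does.

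Consider a stable section of that degree, with trees of degree $\delta_x>0$ in the fibers over points $x$. A line bundle on $\mathcal C$ is determined by its degree and ages. The main component therefore gives a subbundle $\cO(\sum\delta_xx)\subset\mathcal V$, and hence a point $\sigma\in\PP H^0(\mathcal V)$. The section $\sigma$ vanishes wherever a tree is attached. Represent the insertions by linear subspaces of the fibers. If the stable section meets them, then the values of $\sigma$ at the markings satisfy the corresponding linear equations.

For large $n$, we have $H^1(\mathcal V)=0$, and the equations at the first three markings cut out a $\PP^n$ whose general member vanishes nowhere. Each remaining equation, with its marking, moves in a family of hyperplanes without base points. So general choices cut out one reduced point $\sigma$, which vanishes nowhere. Near $\sigma$, the moduli space is $\PP H^0(\mathcal V)$ and is unobstructed. The count is 1.
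\end{proof}

\subsection{Canonical coordinates and the $\mathbf R$-matrix}\label{Rmat}
By Lemma \ref{QH}, the product is semisimple at $\tau=0$. The normalized idempotent coordinates and the eigenvalues of $U$ at $\tau=0$ are
\begin{equation}\label{char}
\sL_{0,\rho}(\varphi(x))=\frac{\sqrt3}{|G|}\,\chi_\rho(x)\,,\qquad u_\rho=3\rho(\omega)^{-1}\,.
\end{equation}
Let $N=\dim H$ and $\bu=\mathrm{Diag}(u_\rho)$. We write $*$ for adjoints with respect to $\eta$ and the standard form on $\CC^N$. The inverse $\mathbf R$-matrix $\sL(z)=\sum\sL_nz^n$ maps $H$ to $\CC^N$ and satisfies \cite{Gi,Te,PPZ}
\begin{align}
\sL(z)\sL(-z)^*&=\mathrm{Id}\,,\nonumber\\
\partial_h\sL_n&=(\partial_h\bu)\,\sL_{n+1}-\sL_{n+1}\,\varphi_h\star\,,\label{flat}\\
\sL_{n+1}U&=\bu\,\sL_{n+1}+\sL_n(n-\mu)\label{hom}
\end{align}
for $n\geq-1$, where $\sL_{-1}=0$. The equations hold on the whole formal neighborhood of $0\in H$. The matrices $\sL$, $\bu-\theta$, and $U-\theta$ are independent of $\theta$.

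\section{Graph sums}

\subsection{Definitions}
Let $\Lambda$ be a $\CC$-algebra. For $\zeta\in\Lambda[[z]]$ with $\zeta(0)$ invertible and $2g-2+n>0$, define the vertex integral
\begin{multline*}
[f_1,\ldots,f_n]_g^\zeta=\sum_{k\geq0}\frac{\zeta(0)^{2-2g-n-k}}{k!}\\
\cdot\int_{\Mb_{g,n+k}}\prod_{r\leq n}f_r(\psi_r)\prod_{r>n}\psi_r\big(\zeta(0)-\zeta(\psi_r)\big)\,.
\end{multline*}
It is homogeneous of degree $2-2g-n$ in $\zeta$. Write $f^\downarrow=(f(z)-f(0))/z$. The dilaton and string equations give, for a variation $\delta\zeta$,
\begin{align}
\delta[f_1,\ldots,f_n]^\zeta_g&=[f_1,\ldots,f_n,-z\,\delta\zeta]_g^\zeta\,,\label{dil}\\
[f_1,\ldots,f_n,\zeta]^\zeta_g&=\sum_r[f_1,\ldots,f_r^\downarrow,\ldots,f_n]_g^\zeta\,.\label{str}
\end{align}

A {\em datum} $(\sL,\se)$ consists of a series $\sL(z)\in\mathrm{Hom}(H,\Lambda^N)[[z]]$ with $\sL(z)\sL(-z)^*=\mathrm{Id}$, and a vector $\se\in H\otimes\Lambda$ for which every $\zeta_\rho=\sL_\rho(z)\se$ is invertible. The correlator
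$$\lan v_1(z),\ldots,v_n(z)\ran_g$$
is the sum over stable graphs with vertices labelled by indices $\rho$, weighted by automorphisms. We place $\sL_\rho(z)v_r(z)$ on each leg, the $(\rho,\sigma)$ entry of
$$\sV(z,w)=\frac{\mathrm{Id}-\sL(z)\sL(w)^*}{z+w}$$
on each edge, and the integral $[\ \cdot\ ]^{\zeta_\rho}$ at each vertex. For insertions independent of $z$, passing to $(\sL(cz),c'\se)$ multiplies the correlator by
\begin{equation}\label{scale}
c^{3g-3+n}\,(c')^{2-2g-n}\,.
\end{equation}

\subsection{Three known evaluations}\label{known}
Define the Stirling series
$$\gamma_b(z)=\exp\Big(\sum_{n\geq1}\frac{(-1)^{n+1}B_{n+1}(b)}{n(n+1)}\,z^n\Big)\,,$$
for which $\Gamma(\frac1z+b)\sim\sqrt{2\pi}\,z^{\frac12-b-\frac1z}e^{-\frac1z}\,\gamma_b(z)$. We have
\begin{equation}\label{gam}
\gamma_{b+1}(z)=(1+bz)\gamma_b(z)\,,\qquad \prod_{n=0}^2\gamma_{n/3}(3z)=\gamma_0(z)\,.
\end{equation}
We use the following results in the graph form of \cite{PPZ}.

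\begin{enumerate}
\item[(A)] {\em Givental-Teleman} \cite{Gi,Te}. For $\sL$ as in Section \ref{Rmat}, the correlators of $(\sL,\one)$ are the ancestor invariants of $S$ at $\tau$.

\item[(B)] {\em Mumford} \cite{Mu}. For any datum, the correlators of $(\gamma_0\sL,\se)$ are given by the graph sum of $(\sL,\se)$ with $c(\mathbb E^\vee)=1-\lambda_1+\lambda_2-\ldots$ inserted in every vertex integral.

\item[(C)] {\em Jarvis-Kimura and Tseng} \cite{JK,Ts}. On $Z(\CC G)$ with the pairing $[xy]/|G|$, the datum
$$\sL_\rho^G(z)\phi_h=\frac{\chi_\rho(\phi_h)}{|G|}\prod_{n=1}^3\gamma_{\alpha_n(h)}(z)\,,\qquad\se=\phi_\id$$
has correlators $\int_{\Mb_{g,n}(BG)}c(-R\pi_*f^*\CC^3)\prod\mathrm{ev}_r^*(\phi_{h_r})$.
\end{enumerate}

Let $\cP_0\subset\cP$ be the subring of elements independent of $\theta$. The correlators in (A) lie in $\cP_0$. Indeed, they are independent of $\theta$ by the unit axiom, depend on $\tau_\id$ through $q^{1/\ell}$ by the divisor axiom, and are homogeneous by the dimension constraint. There are only finitely many monomials in $q^{1/\ell}$ and the $\tau_i$ of each weight.

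\subsection{Variation}
The next result is a form of the infinitesimal Givental action, compare \cite{FSZ}. We include the proof to fix the signs.

\begin{Lemma}\label{var}
Let $\partial$ be a derivation of $\Lambda$. Suppose
$$\partial\sL=z^{-1}\bd\,\sL-\sL\,\sA(z)\,,$$
with $\bd$ diagonal and $\sA=\sum_{n\geq-1}\sA_nz^n$. Define
$$\xi=z(\sA\se-\partial\se)\,,\qquad\sB(z,w)=\frac{\sA(z)-\sA(-w)}{z+w}-\frac{\sA_{-1}}{zw}\,,$$
and write $\sB$ as a bivector $\sum\sB'(z)\otimes\sB''(w)$ using $\eta$. If $\partial v_r=0$, then
\begin{align*}
\partial\lan v_1,\ldots,v_n\ran_g={}&\lan v_1,\ldots,v_n,\xi\ran_g-\sum_r\lan\ldots,(\sA v_r)_+,\ldots\ran_g\\
&+\frac12\sum\lan v_1,\ldots,v_n,\sB',\sB''\ran_{g-1}\\
&+\frac12\sum\lan v_I,\sB'\ran_{g_1}\lan v_J,\sB''\ran_{g_2}\,.
\end{align*}
Here $+$ removes negative powers of $z$, and the last sum is over ordered stable splittings.
\end{Lemma}

\begin{proof}
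The hypotheses give $\bd\sL(0)=\sL(0)\sA_{-1}$ and $\sA(z)^*=-\sA(-z)$. Differentiating and keeping non-negative powers, we find
\begin{align*}
-z\,\partial\zeta&=-\bd\zeta+\sL\xi\,,\\
\partial(\sL v)&=\bd(\sL v)^\downarrow-\sL(\sA v)_+-\sL^\downarrow\sA_{-1}v(0)\,,\\
\partial\sV&=\bd\sV^{\downarrow z}+\sV^{\downarrow w}\bd+\sL^\downarrow(z)\sA_{-1}\sL^\downarrow(w)^*+\sL(z)\,\sB\,\sL(w)^*\,.
\end{align*}
The terms with $\bd$ cancel at each vertex by \eqref{dil} and \eqref{str}. The term $\sL\xi$ attaches a new leg to an existing vertex. Since $\sV(z,0)=-\sL^\downarrow(z)\sL(0)^*$, the two terms with $\sA_{-1}$ attach it to a new trivalent genus 0 vertex on a leg or an edge. Together, these give $\lan v_1,\ldots,v_n,\xi\ran_g$. The term with $(\sA v)_+$ modifies a leg, and the term with $\sB$ cuts an edge.
\end{proof}

Take $\partial=0$, $\bd=\mathrm{Id}$, and $\sA=1/z$. For $v_r$ independent of $z$ and $2g-2+n>0$, we obtain
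\begin{equation}\label{unit}
\lan v_1,\ldots,v_n,\se\ran_g=0\,.
\end{equation}

\section{The $\mathbf R$-matrix of $[\CC^3/G]$}

\subsection{A factorial series}
From now on, $\sL$ is the matrix of Section \ref{Rmat}. With $s=1/z$, define
$$e_n(z)=\frac{1}{(s-1)\cdots(s-n)}=\frac{z^n}{(1-z)\cdots(1-nz)}\,,\qquad
\sM=\sum_{n\geq0}e_n\,\bu^n\,\sL_n\,.$$
Each $z$ coefficient of $\sM$ is a polynomial in $\theta$. Let $\sM[k]$ denote the result of the shift $s\mapsto s+k$.

\begin{Lemma}\label{M}
We have
\begin{enumerate}
\item[(i)] $\sM[1]\,U=\bu\,\sM\,(1-z\mu)$,
\item[(ii)] $z\,\partial_h\sM=(\partial_h\log\bu)\,\sM-\sM\,(1-z\mu)W_h$,
\item[(iii)] $\sM(z)(1-z\mu)\sM(-z)^*=\mathrm{Id}$,
\item[(iv)] $z\,\sM E=\sum_{n\geq0}e_{n+1}\bu^{n+1}\sL_n\one$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We use $e_n[1]=(1-nz)e_n$ and $e_{n+1}[1]=ze_n$. By \eqref{hom},
$$\sM[1]U=\sum_ne_n\bu^{n+1}\sL_n\big((1-nz)+z(n-\mu)\big)\,,$$
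which is (i). By \eqref{flat},
$$z\,\partial_h\sM=\sum_ne_n\bu^{n-1}\Big(nz\,(\partial_h\bu)\sL_n+(1-nz)\big((\partial_h\bu)\sL_n-\sL_n\varphi_h\star\big)\Big)\,.$$
The right side equals $(\partial_h\log\bu)\sM-\bu^{-1}\sM[1]\,\varphi_h\star$, so (ii) follows from (i). For (iv), shift (i) by $-1$ and use $E=U\one$ and $\mu\one=-\one$.

Let $Q$ be the left side of (iii). We may let $\tau$ vary in all of $H$, so that the $u_\rho$ are distinct. Since $U$ is self-adjoint and $\mu$ is skew, (ii) implies
$$z\,\partial_\theta Q=[\bu^{-1},Q]\,.$$
The off-diagonal entries vanish by induction on the power of $z$. The entry $Q_{\rho\rho}$ is independent of $\theta$, so we may evaluate it at $u_\rho=0$. There, it equals $\sL_{0,\rho}(1-z\mu)\sL_{0,\rho}^*=1$.
\end{proof}

\subsection{Propagators}
Since $Y-Y^*=\mu$ and $YY^*=0$, we have
\begin{equation}\label{WH}
1-z\mu=(1-zY)(1+zY^*)\,.
\end{equation}
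Define
$$\sN=\sM\,(1-zY)\,,\qquad\sK=\gamma_0\,\sN\,.$$
By Lemma \ref{M}(iii) and \eqref{WH}, both $(\sN,E)$ and $(\sK,E)$ are data over the ring $\cO[\theta,(\det U)^{-1},\Delta^{ij}]$. Unless stated otherwise, correlators now refer to $(\sK,E)$. For $g\geq2$, we set
$$\sF_g=\lan\ \ran_g\,.$$

\subsection{The orbifold point}
The following result plays the role of the identity of Coates and Iritani in the Appendix of \cite{LP}.

\begin{Prop}\label{orb}
At $\tau=0$ and $\Delta=0$,
$$\lan\varphi_{h_1},\ldots,\varphi_{h_n}\ran_g=\int_{\Mb_{g,n}(BG)}c(-R\pi_*f^*\CC^3)\prod_{r=1}^n\mathrm{ev}_r^*(\phi_{h_r})\,.$$
\end{Prop}

\begin{proof}
By Lemma \ref{QH}, $U\varphi_h=3\varphi_{\omega^{-1}h}$ and $\bu^3=27$. Three applications of Lemma \ref{M}(i), together with \eqref{rot}, give
$$\sM[3]\,\varphi_h=\frac{(s+3b_1)(s+3b_2)(s+3b_3)}{s(s+1)(s+2)}\,\sM\,\varphi_h\,.$$
The same difference equation is satisfied by
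$$\frac{\prod_{n=1}^3\Gamma(\frac s3+b_n)}{\prod_{n=0}^2\Gamma(\frac{s+n}3)}\ \sim\ \frac{\prod_{n=1}^3\gamma_{b_n}(3z)}{\gamma_0(z)}\,.$$
A series in $1/s$ invariant under $s\mapsto s+3$ is constant. Hence
$$\gamma_0\,\sM\,\varphi_h=\sL_0\varphi_h\cdot\prod_n\gamma_{b_n}(3z)\,.$$
In age 2, the factor $1-z\mu_+=1+3b_1z$ raises $b_1$ to $b_1+1=\alpha_3$ by \eqref{gam}. In age 0, we use $\gamma_1=\gamma_0$. In all cases,
$$\sK\,\varphi_h=\sL_0\varphi_h\cdot\prod_n\gamma_{\alpha_n}(3z)\,.$$
By \eqref{char}, the isometry $\varphi_h\mapsto\sqrt3\,\phi_h$ identifies $(\sK,E)$ with the datum $(\sL^G(3z),3^{3/2}\phi_\id)$. The factor \eqref{scale} is $3^{-n/2}$ and cancels against the insertions. Now apply (C).
\end{proof}

\section{The holomorphic anomaly equations}

\subsection{Derivatives}
Let $T\subset H$ be the span of the $\varphi_h$ of age at most 1. Then $E\in T\otimes\cP$ and $Y(T)=0$. By Lemma \ref{M}(ii), \eqref{ric}, and \eqref{WH},
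$$z\,\sD_h\sK=(\partial_h\log\bu)\,\sK-\sK\,\big(W_h+z(Y^*W_h-W_hY)\big)\,.$$
Lemma \ref{var} applies with $\sB=0$. Since $W_hE=\varphi_h$ and $\partial_hE=-\mu\varphi_h=Y^*\varphi_h$, we have $\xi=\varphi_h$. So, for $v_r\in T$,
\begin{equation}\label{der}
\sD_h\lan v_1,\ldots,v_n\ran_g=\lan v_1,\ldots,v_n,\varphi_h\ran_g-\sum_r\lan\ldots,Y^*W_hv_r,\ldots\ran_g\,.
\end{equation}

\begin{Lemma}\label{g1}
For all $g\geq1$, we have $\lan\varphi_i\ran_g=\sF_{g,i}$ and $\lan\varphi_i,\varphi_j\ran_g=\sF_{g,ij}$.
\end{Lemma}

\begin{proof}
By \eqref{der}, we need only calculate $\lan\varphi_i\ran_1$. In the situation of Lemma \ref{var}, we have $\sL\xi=\bd\zeta-z\partial\zeta$. The two graphs of genus 1 with one leg then give
$$\lan\xi\ran_1=\sum_\rho\Big(-\frac1{24}\,\partial\log\zeta_\rho(0)+\frac12\,d_\rho\,\sV_{\rho\rho}(0,0)\Big)\,.$$
Apply the formula to $(\sK,E)$ and to $(\sL,\one)$. For the former,
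$$\zeta_\rho(0)=u_\rho\sL_{0,\rho}\one\,,\qquad \sV(0,0)=-\tfrac1{12}-\bu\sL_1\sL_0^*+\sL_0Y\sL_0^*\,.$$
For the latter, $\zeta_\rho(0)=\sL_{0,\rho}\one$ and $\sV(0,0)=-\sL_1\sL_0^*$. The difference of the two correlators is
$$-\tfrac1{12}\mathrm{tr}(W_i)+\tfrac12\mathrm{tr}(YW_i)=\sF_{1,i}\,.$$
The correlator of $S$ lies in $\cP_0$ and has weight $-\mathrm{wt}(\tau_i)<0$, so it vanishes.
\end{proof}

\subsection{Polynomiality}
We control the behavior at $\theta=\infty$ by comparison with the Gromov-Witten theory of $S$.

\begin{Prop}\label{poly}
We have $(\det U)^{2g-2}\,\sF_g\in\cP[\Delta^{ij}]$.
\end{Prop}

\begin{proof}
By Lemma \ref{M}(iv), $\zeta_\rho$ is $u_\rho$ times an invertible element of $\cO[\theta][[z]]$. The edge terms are polynomial in $\theta$ and $\Delta$. Homogeneity of the vertex integrals gives
$$(\det U)^{2g-2}\,\sF_g\in\cO[\theta,\Delta^{ij}]\,.$$
It therefore suffices to show that the expansion of $\sF_g$ in $\epsilon=1/\theta$ has coefficients in $\cP_0[\Delta^{ij}]$.

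Write $\bu=\theta+\bu'$ and $U=\theta+U'$. By \eqref{scale}, we may replace $(\sK,E)$ by $(\sK(\epsilon z),\epsilon E)$. By \eqref{gam},
$$\sK(\epsilon z)=\sum_n\gamma_{-n}(\epsilon z)\,(1+\epsilon\bu')^n\,z^n\,\sL_n\,(1-\epsilon zY)\,.$$
So we have a datum over $\cO[\Delta^{ij}][[\epsilon]]$ which equals $(\sL,\one)$ at $\epsilon=0$.

Consider the operator $\vartheta=z\partial_z+\bu'/z$. Equation \eqref{hom} reads
$$\vartheta\,\sL=\sL\,(U'/z+\mu)\,.$$
Hence, every $\vartheta^k\sL$ is $\sL$ times a matrix over $\cP_0[z^{-1}]$. Each $x$ coefficient of $\gamma_b(x)$ is a polynomial in $b$, so $\gamma_{-\vartheta}(x)$ is defined. Conjugation by $e^{\bu'/z}$ and the binomial theorem give
\begin{align*}
\gamma_{-\vartheta}(x)\,z^n&=e^{\bu'/z}\sum_{k\geq0}\frac{(-\bu')^k}{k!}\,\gamma_{k-n}(x)\,z^{n-k}\\
&=e^{\bu'/z}\,\gamma_{-n}(x)\,(1+x\bu'/z)^{n-1/x}\,z^n\,.
\end{align*}
Apply the operator to $\sL$ and then set $x=\epsilon z$. We obtain
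$$\sK(\epsilon z)=e^{\mathbf v/z}\,\sL\,\mathsf T\,,\qquad\mathbf v=\epsilon^{-1}\log(1+\epsilon\bu')-\bu'\,,$$
where $\mathsf T=\mathrm{Id}+O(\epsilon)$ has entries in $\cP_0[\Delta^{ij}][z^{\pm1}][[\epsilon]]$.

The equation of Lemma \ref{var} thus holds for $\partial_\epsilon$ with $\bd=\partial_\epsilon\mathbf v$ and $\sA=-\mathsf T^{-1}\partial_\epsilon\mathsf T$. Since $\sK(\epsilon z)$ is an invertible power series in $z$, the equation itself shows that $\sA$ has at most a simple pole. The Lemma expresses the $\epsilon$ derivative of each correlator as a polynomial in correlators with coefficients in $\cP_0[\Delta^{ij}][[\epsilon]]$. At $\epsilon=0$, all correlators lie in $\cP_0$ by (A). Induction on the power of $\epsilon$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{hae}}
Part (i) is Proposition \ref{poly}. The derivation $\sD_E$ in the direction of $E$ satisfies
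$$\sD_E\Delta=Y^*Y=\Delta\mu_+-\mu_-\Delta\,,$$
so it is the weight operator on $\mathcal A$. By \eqref{der} and \eqref{unit}, $\sD_E\sF_g=\lan E\ran_g=0$. Hence $\sF_g$ has weight 0.

For (iii), vary $\Delta$ with $\tau$ fixed. Since $Y\,\delta\Delta=0$, we have $\delta\sK=-\sK\,z\,\delta\Delta$. Lemma \ref{var} applies with $\xi=0$ and $\sB=\delta\Delta$. Together with Lemma \ref{g1}, it gives the anomaly equation.

For (ii), Lemma \ref{M}(ii) shows that $\partial_h+(\mu-1/z)W_h$ is flat for all $z$. So the second structure connection $\partial_h+\mu W_h$ is flat. It preserves $\mathrm{Im}\,\mu$. The flat subbundle with fiber $\mathrm{Im}\,\mu_+$ at $\tau=0$ can thus be written uniquely as $\mathrm{Im}\,Y$ with $Y=\mu_++\Delta$, where $\Delta$ kills $T$ and takes values in $\mathrm{Im}\,\mu_-$. The identity
$$(\partial_h+\mu W_h)Y=YW_hY+\big(\partial_h\Delta-(\Delta-\mu_-)W_h(\mu_++\Delta)\big)$$
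shows that flatness is equivalent to the vanishing of the last bracket. This equation is invariant under $\Delta\mapsto\Delta^*$, so the solution is symmetric. We have constructed $\Delta^{\mathrm{orb}}$.

The induced connection on $H/\mathrm{Im}\,Y\cong T$ is $\nabla_h=\partial_h-Y^*W_h$. It is flat and torsion free, and its flat coordinates are the solutions of \eqref{mm}. By \eqref{der}, the $n^{th}$ covariant derivative of $\sF_g|_{\Delta=\Delta^{\mathrm{orb}}}$ is the $n$-point correlator. At $\tau=0$, correlators with an insertion $\varphi_\id=E/3$ vanish by \eqref{unit}. The others are the Taylor coefficients of $\mathcal F_g$ by Proposition \ref{orb}. \qed

\section{The conifold gap}

\subsection{Vanishing cycles}
Fix a cube root of unity $\nu$. For $\rho\in I_\nu$, the element $u_\rho$ lies in the maximal ideal of $\cO_\nu$ by \eqref{char}. The series \eqref{van} therefore converge, and $a_\rho/u_\rho$ is a unit.

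Let $\Pi_\rho'=\sum_n\frac{(-u_\rho)^n}{n!}\sL_{n+1,\rho}$. Equations \eqref{flat} and \eqref{hom} give $\partial_h\Pi_\rho=-\Pi'_\rho\,\varphi_h\star$ and $\Pi'_\rho U=-\Pi_\rho\mu$. Hence
\begin{equation}\label{Pi}
\partial_h\Pi_\rho=\Pi_\rho\,\mu W_h\,.
\end{equation}
Similarly, $\partial_ha_\rho=\Pi_\rho\varphi_h$.

\begin{Lemma}\label{frames}
Conifold frames at $\nu$ exist.
\end{Lemma}

\begin{proof}
For $\rho,\sigma\in I_\nu$, the function $\Pi_\rho\mu\Pi_\sigma^*$ is constant by \eqref{Pi}. By \eqref{hom}, its value at the closed point is
$$\sL_{0,\rho}\,\mu\,\sL_{0,\sigma}^*=(u_\rho-u_\sigma)\,\sL_{1,\rho}\sL_{0,\sigma}^*=0\,.$$
Equivalently, $P\mu P=0$ for the spectral projector $P$ onto $\ker U$ at the closed point.

Let $\Pi$ be a constant linear combination of the $\Pi_\rho$ which kills all $\varphi_i$ at the closed point. By \eqref{char}, its value there is given by a class function $\chi$ with $\chi(\omega h)=\nu^{-1}\chi(h)$. If $h$ has age 2, then $\omega h$ or $\omega^2h$ is compact by \eqref{sum0}. So $\Pi\mu$ vanishes at the closed point. Along the $\theta$-axis, equation \eqref{Pi} on $\mathrm{Im}\,\mu$ has a simple pole with nilpotent residue $\mu P$. Therefore $\Pi\mu$ vanishes on the axis, and then identically by \eqref{Pi}.

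We thus need only solve $\Pi_\rho\Delta=-\Pi_\rho\mu_+$ for a set of $\rho$ whose vectors $(\Pi_\rho\varphi_i)_i$ are independent at the closed point. A symmetric solution exists if the matrix $\Pi_\rho\mu_+\Pi_\sigma^*$ is symmetric. The latter condition is $\Pi_\rho\mu\Pi_\sigma^*=0$.
\end{proof}

\subsection{Hodge integrals}
Let $\{\ \cdot\ \}_g^\zeta$ be the vertex integral with $c(\mathbb E^\vee)$ inserted. For $2g-2+n>0$ and positive integers $k_r$, define
$$P_g(k_1,\ldots,k_n)=\Big\{\frac1{1-k_1z},\ldots,\frac1{1-k_nz}\Big\}_g^{1/(1-z)}\,.$$
The following result is proven in the Appendix.

\begin{Prop}\label{hodge}
For $n=0$, we have $P_g=\frac{B_{2g}}{2g(2g-2)}$. For $n\geq1$,
$$P_g(k_1,\ldots,k_n)=0\quad\text{if}\quad k_1+\ldots+k_n<2g-2+n\,.$$
\end{Prop}

The case $n=0$ is known. It is the Gauss-Bonnet integral for the Euler characteristic of $M_g$, see \cite{GLN}.

\subsection{Vertex and edge analysis}
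Fix a conifold frame at $\nu$. By (B), $\sF_g$ is the graph sum of $(\sN,E)$ with vertex integrals $\{\ \cdot\ \}^{\zeta_\rho}$, where $\zeta_\rho=\sN_\rho E=\sM_\rho E$. Let $\sV$ now denote the edge term of $\sN$. For $\rho\in I_\nu$, call a series {\em $\rho$-admissible} if it has the form
$$\sum_{k\geq1}\frac{c_k}{1-kz}\,,\qquad c_k\in u_\rho^k\,\cO_\nu\,.$$
We will use the partial fraction expansion
\begin{equation}\label{pf}
e_n(z)\in\frac{(-1)^n}{n!}+\sum_{k=1}^n\mathbb Q\cdot\frac1{1-kz}\,.
\end{equation}

\begin{Lemma}\label{vertex}
Let $\rho\in I_\nu$. If $n\geq1$ and $f_1,\ldots,f_n$ are $\rho$-admissible, then
$\{f_1,\ldots,f_n\}_g^{\zeta_\rho}\in\cO_\nu$. For $n=0$,
$$\{\ \}_g^{\zeta_\rho}\in\frac{B_{2g}}{2g(2g-2)}\,a_\rho^{2-2g}+\cO_\nu\,.$$
\end{Lemma}

\begin{proof}
Let $\zeta^\circ=a_\rho/(1-z)$. By Lemma \ref{M}(iv) and \eqref{van},
$$\mathsf r=z(\zeta^\circ-\zeta_\rho)=\sum_{n\geq1}u_\rho^{n+1}\,\sL_{n,\rho}(\one)\Big(\frac{(-1)^n}{(n+1)!}\,e_1-e_{n+1}\Big)\,.$$
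The constants in \eqref{pf} cancel, so $\mathsf r$ is $\rho$-admissible. It is also divisible by $u_\rho^2$. Taylor's formula and \eqref{dil} give the convergent expansion
$$\{f_1,\ldots,f_n\}_g^{\zeta_\rho}=\sum_{l\geq0}\frac1{l!}\,\{f_1,\ldots,f_n,\underbrace{\mathsf r,\ldots,\mathsf r}_l\}_g^{\zeta^\circ}\,.$$
The $l^{th}$ term is an $\cO_\nu$-linear combination of the expressions
$$a_\rho^{2-2g-n-l}\ u_\rho^{k_1+\ldots+k_{n+l}}\ P_g(k_1,\ldots,k_{n+l})\,.$$
By Proposition \ref{hodge}, these lie in $\cO_\nu$ unless $n=l=0$. The remaining case gives the stated pole.
\end{proof}

\begin{Lemma}\label{edge}
Each $\sV_{\rho\sigma}(z,w)$ is a convergent sum of products $f(z)f'(w)$ of series over $\cO_\nu$, where $f$ is $\rho$-admissible if $\rho\in I_\nu$, and $f'$ is $\sigma$-admissible if $\sigma\in I_\nu$.
\end{Lemma}

\begin{proof}
There is nothing to prove if neither index lies in $I_\nu$. By symmetry, assume $\rho\in I_\nu$. By \eqref{pf}, the entries of $\sM_\rho-\Pi_\rho$ are $\rho$-admissible. The frame condition $\Pi_\rho Y=0$ removes the term linear in $z$ from the partial fraction expansion of $\sN_\rho=\sM_\rho(1-zY)$. Hence
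$$\sN_\rho(z)=\sum_{k\geq0}\frac{c_{\rho,k}}{1-kz}\,,$$
with covectors $c_{\rho,k}$ divisible by $u_\rho^k$. Using $\sN_\rho(-w)\sN_\sigma(w)^*=\delta_{\rho\sigma}$, we find
$$\sV_{\rho\sigma}=\frac{\big(\sN_\rho(-w)-\sN_\rho(z)\big)\sN_\sigma(w)^*}{z+w}=-\sum_{k\geq1}\frac{k\,c_{\rho,k}\,\sN_\sigma(w)^*}{(1-kz)(1+kw)}\,.$$
The claim follows if $\sigma\notin I_\nu$.

If $\sigma\in I_\nu$, then $\sN_\rho$ and $\sN_\sigma$ are rational functions modulo every power of the maximal ideal. The residue of $\sN_\rho(z)\sN_\sigma(-z)^*=\delta_{\rho\sigma}$ at $z=1/k$ gives $c_{\rho,k}\sN_\sigma(-1/k)^*=0$. So $\sV_{\rho\sigma}$ has no pole at $w=-1/k$, and partial fractions in $w$ yield
\[
\sV_{\rho\sigma}=-\sum_{k,l\geq1}\frac{kl}{k+l}\,\frac{c_{\rho,k}\,c_{\sigma,l}^*}{(1-kz)(1-lw)}\,.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{gap}}
Consider a graph with at least one edge, and expand all edges by Lemma \ref{edge}. A vertex labelled by $\rho\in I_\nu$ receives at least one insertion, and all its insertions are $\rho$-admissible. Its integral lies in $\cO_\nu$ by Lemma \ref{vertex}. At the other vertices, $\zeta_\rho(0)$ is a unit, so their integrals lie in $\cO_\nu$ as well. We may sum the expansion term by term because the pole order of each vertex integral is bounded independently of the insertions. The graph therefore contributes an element of $\cO_\nu$.

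The graphs without edges contribute $\sum_\rho\{\ \}_g^{\zeta_\rho}$. Lemma \ref{vertex} gives the required polar terms. \qed

\subsection{Proof of Theorem \ref{det}}
We argue by induction on $g$. The derivations $\sD_i$ kill $\CC[[m]]$, so the anomaly equations for $\sF_g$ and $\sF'_g$ have the same right side. Hence
$$\sF'_g-\sF_g=\frac{Q}{(\det U)^n}\,,\qquad Q\in\cP_0[\theta]\,.$$
By the gap condition and Lemma \ref{frames}, the quotient lies in $\cO_\nu$ for all three $\nu$. Since $\cO$ is a complete local ring,
$$\cO[\theta]/(\det U)^n=\prod_\nu\cO_\nu/(\det U)^n\,.$$
So the remainder of $Q$ on division by the monic polynomial $(\det U)^n$ vanishes, and $\sF'_g-\sF_g\in\cP$. The elements of weight 0 in $\cP$ are the series in $m$.

Finally, the masses solve \eqref{mm}, so $t_h=\tau_h$ for noncompact $h$. A series in $m$ thus does not affect the coefficients of $\mathcal F_g$ with a compact insertion. \qed

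\section{Calculations in low genus}\label{calc}
We set $q=1$ and write $D=\theta^3+27$ and $w=\theta+3$.

Let $G=\ZZ_3$. There is one propagator, given by $\Delta(p^2)=\delta\cdot\one$. With $x=\theta^2+18\delta$ and $y=x+\theta^2$, the definitions give
$$\sD_\omega x=\frac{y^2}{2D}\,,\qquad\Gamma_{\omega\omega}^\omega=\frac y{2D}\,,\qquad\sF_{1,\omega}=\frac{x}{4D}\,.$$
At $\nu=1$, the conifold frame and the vanishing period satisfy
$$y=-6w+O(w^2)\,,\qquad \sqrt3\,a=w+\tfrac1{18}w^2+O(w^3)\,.$$
Theorems \ref{hae} and \ref{gap} yield, up to a constant,
$$\sF_2^{\ZZ_3}=\frac{5x^3-9\theta^2x^2+6\theta^4x}{1728\,D^2}-\frac{\theta^6}{1080\,D^2}+\frac{\theta^3}{4320\,D}\,.$$
At the orbifold point, $x=O(\theta^5)$ and $t=\theta-\theta^4/648+\ldots$. The genus 2 invariants with 3 and 6 insertions are therefore $\frac1{19440}$ and $-\frac{13}{11664}$, in agreement with \cite{ABK}.

The generators of \cite{LP} are $L^3=-27\theta^3/D$ and $A_2=x/(18\theta^2)$. By Theorem \ref{hae}(i) and homogeneity, $\sF_g$ is a polynomial in $L^3$ and $A_2$ with $L$ degrees in $[0,6g-6]$. This is the sharper range asked about in \cite{LP}.

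Now let $G$ be the Heisenberg group of order 27, with its 8 masses set to 0. The only compact class is $\omega$, and $\Delta^{\omega\omega}=9\delta$. The formulas for $\sD_\omega x$ and $\Gamma^\omega_{\omega\omega}$ are unchanged, while
$$\det U=w^8D\,,\qquad\sF_{1,\omega}=\frac x{4D}-\frac2{3w}\,.$$
The nine linear characters lie in $I_1$. Each period $a_\rho$ is $\frac19\dim\rho$ times the corresponding period for $\ZZ_3$. Up to a constant, we find
$$\sF_2=9\,\sF_2^{\ZZ_3}+\frac{5y}{18w^2}-\frac{xy}{12Dw}-\frac9{w^2}+\frac{17}{6w}\,.$$
The invariants with a single insertion $\phi_\omega$ are $-\frac29$ in genus 1 and $\frac{19}{54}$ in genus 2.

\appendix

\section{The Hodge integral identity}

\subsection{Overview}
We prove Proposition \ref{hodge} by transporting the Toda equation for Hurwitz numbers \cite{Ok,Pa} to another point of the large phase space. For related uses of the equation without insertions, see \cite{DYZ,GLN}.

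\subsection{The Toda equation}
For $t(z)=\sum t_nz^n$, let
$$\mathcal H=\sum_g\hbar^{2g}\mathcal H_g=\sum_{2g-2+n>0}\frac{\hbar^{2g}}{n!}\int_{\Mb_{g,n}}c(\mathbb E^\vee)\prod_{r=1}^nt(\psi_r)\,.$$
Let $\mathsf H=\sum\hbar^{2g}\,\mathrm{Hur}_{g,\kappa}\,p_\kappa/b!$. Here $\mathrm{Hur}_{g,\kappa}$ is the weighted count of connected genus $g$ covers of $\PP^1$ with profile $\kappa$ over $\infty$ and $b$ simple branch points. Define
$$\mathcal D=\sum_kkp_k\frac{\partial}{\partial p_k}\,,\qquad\mathsf C(X)=\frac{e^{\hbar X}-2+e^{-\hbar X}}{\hbar^2}\,.$$
Okounkov's Toda equation \cite{Ok}, with the second profile specialized to be unramified, is
$$\partial_{p_1}\mathcal D\,\mathsf H=\exp\big(\mathsf C(\mathcal D)\,\mathsf H\big)\,.$$
With $\tilde p_k=\frac{k^k}{k!}p_k$ and $t(z)=\sum_k\frac{\tilde p_k}{1-kz}$, the ELSV formula \cite{ELSV} states
$$\mathsf H=\mathcal H+\sum_k\frac{\tilde p_k}{k^2}+\frac12\sum_{k,l}\frac{\tilde p_k\tilde p_l}{k+l}\,.$$

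Under the substitution, $\mathcal D=\sum t_{n+1}\partial_{t_n}$ and $\partial_{p_1}=\sum\partial_{t_n}$. The string equation $\partial_{t_0}\mathcal H=\mathcal D\mathcal H+t_0^2/2$ gives
$$\mathcal D\mathsf H=\partial_{t_0}\mathcal H+\sum_k\frac{\tilde p_k}k\,,\qquad\mathcal D^{2n}\mathsf H=\partial_{t_0}^{2n}\mathcal H\quad(n\geq1)\,.$$
Any finite set of the $t_n$ are independent linear forms in the $p_k$. Hence, the identity
\begin{equation}\label{toda}
1+\sum_n\partial_{t_n}\partial_{t_0}\mathcal H=\exp\big(\mathsf C(\partial_{t_0})\,\mathcal H\big)
\end{equation}
holds in the free variables $t_n$.

\subsection{Proof of Proposition \ref{hodge}}
Each $\mathcal H_g$ is a power series in $t_0,t_1$ whose coefficients are polynomials in the other variables. We may therefore substitute
$$t(z)=z+a-\sum_{k\geq1}\frac{x_k}{1-kz}$$
and expand at the point $a=x_1=1$, $x_2=x_3=\ldots=0$. There, $t(z)=z(1-\frac1{1-z})$, and so
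\begin{equation}\label{PH}
P_g(k_1,\ldots,k_n)=(-1)^n\,\partial_{x_{k_1}}\cdots\partial_{x_{k_n}}\mathcal H_g\,.
\end{equation}
Define
$$\Phi=\mathcal H-a\sum_k\frac{x_k}k+\frac12\sum_{k,l}\frac{x_kx_l}{k+l}\,.$$
The added terms do not affect \eqref{PH} in the stable range. The string and dilaton equations and \eqref{toda} become
\begin{align*}
\sum_kkx_k\partial_{x_k}\Phi&=-\frac{a^2}2\,,\\
\Big(a\partial_a+\sum_kx_k\partial_{x_k}\Big)\Phi_g&=(2-2g)\Phi_g-\frac{\delta_{g,1}}{24}\,,\\
-\partial_{x_1}\partial_a\Phi&=\exp\big(\mathsf C(\partial_a)\,\Phi\big)\,.
\end{align*}
By the first two equations,
$$\Phi=-\frac{a^2}2\log x_1+\Phi^\circ(a)+\sum_{\kappa}\Phi^\kappa(a)\,x_1^{-|\kappa|}\,x_\kappa\,,$$
$$\Phi^\kappa=\sum_gc_{g,\kappa}\,\hbar^{2g}\,a^{|\kappa|+2-2g-l(\kappa)}\,.$$
The sum is over nonempty partitions $\kappa$ with all parts at least 2, of size $|\kappa|$ and length $l(\kappa)$.

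At $x_2=x_3=\ldots=0$, the third equation reads $\mathsf C(\partial_a)\Phi^\circ=\log a$. Inverting $\mathsf C(X)/X^2$, we find
$$\partial_a^2\Phi^\circ=\log a+\sum_{g\geq1}\frac{(2g-1)B_{2g}}{2g}\,\hbar^{2g}\,a^{-2g}\,.$$
Since $\Phi^\circ_g=P_g\,a^{2-2g}$ for $g\geq2$, the case $n=0$ follows.

At $x_1=1$, the third equation now reads
$$a+\sum_\kappa|\kappa|\,\partial_a\Phi^\kappa\,x_\kappa=a\,\exp\Big(\sum_\kappa\mathsf C(\partial_a)\Phi^\kappa\,x_\kappa\Big)\,.$$
We claim that no $\Phi^\kappa$ contains a negative power of $a$. By induction on $l(\kappa)$, the series
$$\big(a\,\mathsf C(\partial_a)-|\kappa|\,\partial_a\big)\,\Phi^\kappa$$
contains none. Suppose $g$ is minimal with $c_{g,\kappa}\neq0$ and $d=|\kappa|+2-2g-l(\kappa)<0$. The lower genus terms of $\Phi^\kappa$ are polynomials in $a$. The coefficient of $\hbar^{2g}a^{d-1}$ in the displayed series is then
$$d\,(d-1-|\kappa|)\,c_{g,\kappa}\neq0\,,$$
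a contradiction.

We have proven the vanishing when all $k_r\geq2$. An insertion with $k_r=1$ is a derivative in $x_1$ and raises both sides of the inequality $\sum k_r<2g-2+n$ by 1. So the vanishing holds whenever some $k_r\geq2$. If all $k_r=1$, the inequality forces $g\geq2$, and $\Phi^\circ_g$ is independent of $x_1$. \qed

\begin{thebibliography}{99}

\bibitem{ABK} M. Aganagic, V. Bouchard, and A. Klemm, {\em Topological strings and (almost) modular forms}, Comm. Math. Phys. {\bf 277} (2008).

\bibitem{BCOV} M. Bershadsky, S. Cecotti, H. Ooguri, and C. Vafa, {\em Kodaira-Spencer theory of gravity and exact results for quantum string amplitudes}, Comm. Math. Phys. {\bf 165} (1994).

\bibitem{Br} A. Brini, {\em Conifold gap and all-genus mirror symmetry for local $\PP^2$}, arXiv:2509.19298.

\bibitem{BM} A. Brini and J. Ma, {\em Integral and higher-genus quantum McKay correspondence in type D}, arXiv:2610.22359.

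\bibitem{BG} J. Bryan and A. Gholampour, {\em The quantum McKay correspondence for polyhedral singularities}, Invent. Math. {\bf 178} (2009).

\bibitem{CGYZ} H.-L. Chang, S. Guo, L. You, and H. Zhang, {\em Conifold gap for the quintic threefold}, arXiv:2609.13921.

\bibitem{CCFZ1} J. Chen, L. Chen, B. Fang, and Z. Zong, {\em Conifold gap theorem for topological recursion}, arXiv:2608.11960.

\bibitem{CCFZ2} J. Chen, L. Chen, B. Fang, and Z. Zong, {\em Conifold factorization in topological recursion and Gromov-Witten theory}, arXiv:2610.01557.

\bibitem{CI} T. Coates and H. Iritani, {\em Gromov-Witten invariants of local $\PP^2$ and modular forms}, Kyoto J. Math. {\bf 61} (2021).

\bibitem{Du} B. Dubrovin, {\em Geometry of 2D topological field theories}, Lecture Notes in Math. {\bf 1620}, Springer, 1996.

\bibitem{DYZ} B. Dubrovin, D. Yang, and D. Zagier, {\em Classical Hurwitz numbers and related combinatorics}, Mosc. Math. J. {\bf 17} (2017).

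\bibitem{ELSV} T. Ekedahl, S. Lando, M. Shapiro, and A. Vainshtein, {\em Hurwitz numbers and intersections on moduli spaces of curves}, Invent. Math. {\bf 146} (2001).

\bibitem{FSZ} C. Faber, S. Shadrin, and D. Zvonkine, {\em Tautological relations and the $r$-spin Witten conjecture}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 43} (2010).

\bibitem{FLYZ} B. Fang, C.-C. M. Liu, S. Yu, and Z. Zong, {\em Topological recursion, crepant transformation conjecture, and holomorphic anomaly equations}, arXiv:2612.45979.

\bibitem{GV} D. Ghoshal and C. Vafa, {\em $c=1$ string as the topological theory of the conifold}, Nuclear Phys. B {\bf 453} (1995).

\bibitem{GLN} A. Giacchetto, D. Lewa\'nski, and P. Norbury, {\em An intersection-theoretic proof of the Harer-Zagier formula}, arXiv:2112.11137.

\bibitem{Gi} A. Givental, {\em Semisimple Frobenius structures at higher genus}, Int. Math. Res. Not. (2001).

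\bibitem{HKR} B. Haghighat, A. Klemm, and M. Rauch, {\em Integrability of the holomorphic anomaly equations}, JHEP {\bf 10} (2008), 097.

\bibitem{HK} M.-x. Huang and A. Klemm, {\em Holomorphic anomaly in gauge theories and matrix models}, JHEP {\bf 09} (2007), 054.

\bibitem{IMM} H. Iritani, E. Mann, and T. Mignon, {\em Quantum Serre theorem as a duality between quantum D-modules}, arXiv:1412.4523.

\bibitem{JK} T. Jarvis and T. Kimura, {\em Orbifold quantum cohomology of the classifying space of a finite group}, arXiv:math/0112037.

\bibitem{LP} H. Lho and R. Pandharipande, {\em Crepant resolution and the holomorphic anomaly equation for $[\CC^3/\ZZ_3]$}, with an appendix by T. Coates and H. Iritani, arXiv:1804.03168.

\bibitem{Mu} D. Mumford, {\em Towards an enumerative geometry of the moduli space of curves}, in Arithmetic and Geometry II, Birkh\"auser, 1983.

\bibitem{Ok} A. Okounkov, {\em Toda equations for Hurwitz numbers}, Math. Res. Lett. {\bf 7} (2000).

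\bibitem{Pa} R. Pandharipande, {\em The Toda equations and the Gromov-Witten theory of the Riemann sphere}, Lett. Math. Phys. {\bf 53} (2000).

\bibitem{PPZ} R. Pandharipande, A. Pixton, and D. Zvonkine, {\em Relations on $\Mb_{g,n}$ via 3-spin structures}, J. Amer. Math. Soc. {\bf 28} (2015).

\bibitem{Te} C. Teleman, {\em The structure of 2D semi-simple field theories}, Invent. Math. {\bf 188} (2012).

\bibitem{Ts} H.-H. Tseng, {\em Orbifold quantum Riemann-Roch, Lefschetz and Serre}, Geom. Topol. {\bf 14} (2010).

\bibitem{Za} E. Zaslow, {\em Topological orbifold models and quantum cohomology rings}, arXiv:hep-th/9211119.

\bibitem{XY} {\em The conifold gap from the $x$-$y$ swap: local recursion, the formal quintic, and toric mirrors}, arXiv:2612.09808.

\end{thebibliography}

\end{document}
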